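\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{assA}{Assumption (A)}
\newtheorem*{assB}{Assumption (B)}
\newtheorem*{assC}{Assumption (C)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\pS}{\mathcal{S}}
\newcommand{\Ah}{\hat{A}}
\newcommand{\til}{\widetilde}
\newcommand{\la}{\langle}
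\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\newcommand{\dvol}{\mathrm{dvol}}

\title{A higher Callias theorem\\ and foliations of positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider Dirac--Schrödinger operators which are positive by the Lichnerowicz formula. We prove that all higher $\Ah$-genera of the submanifold on which the index is localised must then vanish, without any hypothesis on the fundamental group. Our main application extends the vanishing theorems of Connes and Zhang, for foliations with leaves of positive scalar curvature, to every rational cohomology class of the fundamental group. In particular, no closed aspherical manifold carries such a foliation.
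\end{abstract}

\section{Introduction}

Let $\D$ be the Dirac operator on a complete spin manifold $X$, and let $\pS$ be a potential which is invertible outside a compact set. The Callias Theorem \cite{Cal78,Ang93} computes the index of the associated Dirac--Schrödinger operator on a compact submanifold $N\subset X$. Van den Dungen \cite{vdD25} has extended this theorem to potentials consisting of unbounded operators on a Hilbert module over a $C^*$-algebra $A$, in which case the index lies in $K_0(A)$.

In geometry, such theorems are combined with the Lichnerowicz formula. If the scalar curvature dominates the derivative of the potential, then the operator is invertible, and hence $\Ah(N)=0$. One would like to conclude more generally that the \emph{higher $\Ah$-genera}
\begin{equation}\label{eq:higher}
\big\la \Ah(N)\, x , [N] \big\ra , \qquad x\in H^*(B\Gamma;\Q), \quad \Gamma=\pi_1(X),
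\end{equation}
vanish. The established approach takes $A=C^*\Gamma$ and shows that an index in $K_*(C^*\Gamma)$ is zero \cite{Ros83,Cec20}. Recovering the numbers \eqref{eq:higher} from this index requires the strong Novikov conjecture for $\Gamma$.

There are two settings in which this difficulty is prominent. The first is that of a closed manifold of positive scalar curvature, where $N=X$ and no potential is needed. Here it has recently been overcome. The preprint \cite{OAI26a} proves that such a manifold is rationally inessential, which settles the aspherical conjecture of Gromov and Lawson. The preprint \cite{HA26} proves that all its higher $\Ah$-genera vanish if its universal cover is spin.

The second setting is that of a \emph{foliation} $F\subset TM$ whose leaves have positive scalar curvature. Here $M$ is not known to admit a metric of positive scalar curvature, and a potential is essential. Connes \cite{Con86} proved that $\Ah(M)=0$ if $F$ is spin, by passing to a non-compact fibration over $M$. Zhang \cite{Zha17} proved the same if $M$ is spin, using a Dirac--Schrödinger operator on this fibration. Later work treats enlargeable manifolds and band widths \cite{BH19,SWZ22,Che26} and shows that the Rosenberg index vanishes \cite{SuYi25}; see also the discussion in \cite{Gro23}. To our knowledge, all results about higher $\Ah$-genera in this setting depend on largeness or Novikov-type hypotheses.

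Our goal is to remove these hypotheses. We prove a vanishing theorem for the numbers \eqref{eq:higher} which allows for a potential and for twisting bundles (Theorem~\ref{thm:Callias}), and we deduce the following (see \S\ref{subsec:fol} for a more general statement).

\begin{main}
Let $M$ be a closed connected oriented manifold with a foliation $F$ whose leaves have positive scalar curvature. Suppose that $F$ or $TM$ becomes spin on the universal cover. Then
\[
\big\la \Ah(F)\, P(TM/F)\, x , [M] \big\ra = 0
\]
for every $x\in H^*(B\pi_1(M);\Q)$ and every polynomial $P$ in the Pontryagin classes. In particular, no closed aspherical manifold carries a foliation with leaves of positive scalar curvature.
\end{main}

For $x=1$ this is due to Connes and Zhang, and for $F=TM$ it is the result of \cite{HA26}.

Our proof deforms the Dirac--Schrödinger operator itself. We enlarge the metric until the classifying map can be made to vary arbitrarily slowly, while losing arbitrarily little weighted scalar curvature. Enlarging the metric can only decrease the twisting curvature and the derivative of the potential, so the operator remains invertible.

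As far as we are aware, the strategy of stretching a metric successively along a large family of distance functions originates in \cite{OAI26a,OAI26b}, and we make no claim to it. The underlying computation goes back to the use of Jang's equation by Schoen and Yau \cite{SY81}. We give a complete proof of the version needed here, and no result of \cite{OAI26a,OAI26b,HA26} is used. Our version moves $k$ functions by at most a constant times $\sqrt{\log(4k)}$, which is small enough to overcome the exponential growth of $\Gamma$.

The paper is organised as follows. Section~\ref{sec:background} recalls weighted scalar curvature and the measured index theorem. Section~\ref{sec:results} contains the assumptions and the results, together with some special cases. The proofs occupy the remaining sections: Section~\ref{sec:stretch} establishes the stretching theorem, and Section~\ref{sec:proof} applies it to Dirac--Schrödinger operators and then to foliations. The Appendix contains a curvature formula and the solution of a quasilinear equation.

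\subsection{Notation}

Manifolds and foliations are smooth, and connections are compatible with the bundle metrics. For a bundle $E$ with connection and a section or endomorphism $w$ of $E$, we write
\[
|R^E| := \sup_{|v|,|v'|\le1}\|R^E(v,v')\| , \qquad |\nabla w| := \sup_{|v|\le1}\|\nabla_v w\| .
\]
Neither function increases when the Riemannian metric is enlarged.

For an oriented Euclidean bundle $U$ of even rank, $\Sigma(U)$ denotes its locally defined spinor bundle. The class $\ch\Sigma(U)$ is a polynomial in the Pontryagin classes of $U$ with non-zero constant term. For a $\Z_2$-graded bundle $\E$ we put $\ch\E:=\ch\E^+-\ch\E^-$. Classes on $B\pi_1(X)$ are pulled back to $X$ and its submanifolds without change of notation. The universal cover of $X$ is $\til X$.

\section{Background}\label{sec:background}

\subsection{Weighted scalar curvature}

For a metric $g$ and a smooth positive measure $\mu=e^{-\varphi}\dvol_g$, the weighted scalar curvature \cite{Per02} is
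\[
\Sc(g,\mu) := \scal_g + 2\Delta\varphi - |\nabla\varphi|^2 , \qquad \Delta=\dv\nabla .
\]
We write $\dv_\mu\xi=\dv\xi-\xi(\varphi)$; this operator depends only on $\mu$. Integrating $|2\nabla v+v\nabla\varphi|^2\ge0$ gives, for compactly supported Lipschitz functions $v$,
\begin{equation}\label{eq:weight}
\int \big(4|\nabla v|^2+\scal_g v^2\big)\,\dvol_g \ge \int \Sc(g,\mu)\,v^2\,\dvol_g .
\end{equation}

\begin{defn}\label{defn:datum}
Let $Y$ be a connected oriented manifold of even dimension $d$. A \emph{twisting datum} $(U,\E,\pS)$ on $Y$ consists of:
\begin{itemize}
\item an oriented Euclidean bundle $U$ of even rank with connection, such that $TY\oplus U$ becomes spin on $\til Y$;
\item a $\Z_2$-graded Hermitian bundle $\E$ with a connection preserving the grading;
\item an odd self-adjoint endomorphism $\pS$ of $\E$, the \emph{potential}.
\end{itemize}
We denote the curvature of $\Sigma(U)\otimes\E$ by $R^{\mathrm{tw}}$.
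\end{defn}

For any metric $g$ on $\til Y$, consider the bundle $\Sigma(T\til Y\oplus U)\otimes\E$, which is locally $\Sigma(T\til Y)\otimes\Sigma(U)\otimes\E$. It carries a twisted Dirac operator $\D$. If $\mathsf G$ denotes the chirality operator of $\Sigma(T\til Y)$, the \emph{Dirac--Schrödinger operator}
\[
\D_\pS := \D+\mathsf G\,\pS
\]
is odd for the product of $\mathsf G$ and the grading of $\E$.

\begin{lem}\label{lem:Lich}
For every smooth positive measure $\mu$ and every compactly supported smooth section $\psi$, we have
\[
\|\D_\pS\psi\|^2 \ge \int \Big\la \Big(\tfrac14\Sc(g,\mu)+\pS^2-d^2|R^{\mathrm{tw}}|-d|\nabla\pS|\Big)\psi,\psi\Big\ra\,\dvol_g .
\]
\end{lem}
\begin{proof}
Since $\mathsf G\pS$ anticommutes with Clifford multiplication, $\D_\pS^2-\D^2-\pS^2$ is an endomorphism of norm at most $d|\nabla\pS|$. Now apply the Lichnerowicz formula, Kato's inequality, and \eqref{eq:weight} with $v=|\psi|$.
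\end{proof}

\subsection{The measured index theorem}\label{subsec:measured}

Let $Y$ be closed, with a twisting datum, and put $\Gamma=\pi_1(Y)$. The lifts of deck transformations to the spin structure of $T\til Y\oplus U$ form a central extension $\hat\Gamma$ of $\Gamma$ by $\{\pm1\}$.

By a theorem of Hjorth and Molberg \cite{HM06}, every countably infinite group has a free continuous action on the Cantor set which preserves a Borel probability measure. Let $\hat\Omega$ be such a space for $\hat\Gamma$; if $\hat\Gamma$ is finite, take $\hat\Omega=\hat\Gamma$. Then $\Gamma$ acts freely on the compact zero-dimensional space $\Omega:=\hat\Omega/\{\pm1\}$, preserving a probability measure $\nu$. The quotient
\[
Z := (\Omega\times\til Y)/\Gamma
\]
is a compact foliated space fibred over $Y$, with invariant transverse measure $\nu$. Each leaf is a copy of $\til Y$.

We call a function, leafwise tensor or leafwise measure on $Z$ \emph{admissible} if it is smooth along the leaves and all its leafwise derivatives are continuous on $Z$. For an admissible metric, the leaves are complete and have uniformly bounded geometry.

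Fix an admissible metric. The spinor bundles of the leaves assemble to the bundle $(\hat\Omega\times\Sigma(T\til Y\oplus U))/\hat\Gamma$ over $Z$. For a Hermitian bundle $W\to Z$ with an admissible leafwise connection, we thus obtain a leafwise operator $\D_\pS^W$, in which $\E$ is replaced by $\E\otimes W$.

\begin{thm}[Connes \cite{Con82}; see {\cite[Ch.~VIII]{MS06}} for foliated spaces]\label{thm:measured}
The $\nu$-index of $(\D_\pS^W)^+$, that is, the difference of the von Neumann dimensions of the leafwise $L^2$-kernels of $(\D_\pS^W)^\pm$, equals (up to a sign depending only on $d$)
\[
I(W) := \int_Z \Ah(TZ)\,\ch\Sigma(U)\,\ch\E\,\ch W\;d\nu .
\]
\end{thm}

The number $I(W)$ does not depend on the metric or the connections, and $I$ extends to a linear form on $K^0(Z)\otimes\Q$. If $W$ is pulled back from $Y$, then $\nu(\Omega)=1$ gives
\begin{equation}\label{eq:pullback}
I(W)=\big\la \Ah(Y)\ch\Sigma(U)\ch\E\,\ch W,[Y]\big\ra .
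\end{equation}

\section{A higher Callias-type theorem}\label{sec:results}

\subsection{Potentials given by a section}

\begin{assA}
Let $X$ be a connected oriented Riemannian manifold of dimension $d$, not necessarily complete. Let $U$ be an oriented Euclidean bundle of even rank with connection, such that $TX\oplus U$ becomes spin on $\til X$. Let $T$ be a Hermitian bundle with connection.
\end{assA}

\begin{assB}
Let $V\to X$ be a Euclidean spin bundle of even rank with connection, and let $w$ be a section of $V$ transverse to the zero section. We assume that there is a $\rho>0$ such that:
\begin{description}
\item[(B1)] the set $K:=\{|w|\le\rho\}$ is compact;
\item[(B2)] on $K$ we have $|\nabla w|\le1$ and
\[
\scal > (d+1)^2\Big(\frac{\pi^2}{\rho^2}+4\,\big|R^{\Sigma(U)\otimes\Sigma(V)\otimes T}\big|\Big).
\]
\end{description}
\end{assB}

The zero set $N:=w^{-1}(0)$ is a closed oriented submanifold with normal bundle $V|_N$. The relevant potential is Clifford multiplication by $w$, suitably rescaled.

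\begin{thm}[Higher Callias Theorem]\label{thm:Callias}
Under assumptions (A) and (B), we have
\[
\big\la \Ah(N)\,\ch\Sigma(U)\,\ch T\; x,[N]\big\ra=0
\qquad\text{for every } x\in H^*(B\pi_1(X);\Q).
\]
\end{thm}

The constant in (B2) is not sharp. What matters is that it depends neither on $\pi_1(X)$ nor on $x$.

\subsection{Foliations}\label{subsec:fol}

\begin{assC}
Let $M$ be a connected oriented manifold, and let $F\subset TM$ be an integrable subbundle with normal bundle $Q:=TM/F$. We assume:
\begin{description}
\item[(C1)] $F$ carries a metric $g_F$ whose leafwise scalar curvature satisfies $\scal_F\ge\sigma$ for some constant $\sigma>0$;
\item[(C2)] $F$ or $TM$ becomes spin on $\til M$;
\item[(C3)] for some $l\ge0$ there is a proper smooth map $f\colon M\to\R^l$, with regular value $0$, such that $|df(v)|\le|v|_{g_F}$ for all $v\in F$.
\end{description}
\end{assC}

\begin{thm}\label{thm:fol}
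Under assumption (C), the submanifold $N:=f^{-1}(0)$ satisfies
\[
\big\la \Ah(F)\,P(Q)\,x,[N]\big\ra=0
\]
for every $x\in H^*(B\pi_1(M);\Q)$ and every polynomial $P$ in the Pontryagin classes.
\end{thm}

Since $\Ah(M)=\Ah(F)\Ah(Q)$, one may replace $\Ah(F)$ by $\Ah(M)$ in this statement.

\subsection{Special cases}

For $l=0$, assumption (C3) says that $M$ is closed, and we obtain the theorem stated in the Introduction. We spell out its last assertion.

\begin{coro}\label{coro:asph}
Let $M^n$ be a closed connected manifold with a foliation whose leaves have positive scalar curvature. Then $M$ is not aspherical. If $M$ is oriented and (C2) holds, then $[M]$ maps to zero in $H_n(B\pi_1(M);\Q)$, and the simplicial volume of $M$ vanishes.
\end{coro}
\begin{proof}
For the second assertion, take $l=0$, $P=1$ and $x$ of degree $n$ in Theorem~\ref{thm:fol}. The statement on simplicial volume follows from Gromov's mapping theorem. If $M$ were aspherical, we could pass to an oriented cover of degree at most two. Since $\til M$ is contractible, (C2) would hold, and we would contradict the second assertion.
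\end{proof}

For $l=1$ we obtain the hypersurface obstruction of the classical Callias Theorem, now for all classes $x$ and under a leafwise curvature bound only.

\begin{coro}\label{coro:hyp}
Let $M$ be a complete connected oriented Riemannian manifold with a foliation $F$ such that (C1) holds for the induced metric and (C2) holds. Let $N$ be a closed hypersurface which divides $M$ into two parts with common boundary $N$. Then $\la\Ah(N)\,x,[N]\ra=0$ for every $x\in H^*(B\pi_1(M);\Q)$.
\end{coro}
\begin{proof}
Apply Theorem~\ref{thm:fol} with $P(Q)=\Ah(Q)$ and with $f$ a smoothing of half the signed distance to $N$.
\end{proof}

\begin{remark}
Our results are rational and require a spin condition. They concern classes of the fundamental group, and we do not treat general classes on the classifying space of the holonomy groupoid. We also do not decide whether a closed manifold with leaves of positive scalar curvature must itself admit a metric of positive scalar curvature.
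\end{remark}

\section{Stretching the metric}\label{sec:stretch}

Throughout this section, $Z$ is the foliated space of \S\ref{subsec:measured}, with leaves of dimension $d$. All derivatives are taken along the leaves. We fix an admissible positive measure $\mu$, which is kept unchanged while the metric varies, and we abbreviate $\Sc(g):=\Sc(g,\mu)$. Our aim is the following result.

\begin{thm}\label{thm:stretch}
Let $g$ be an admissible metric, and let $f_1,\dots,f_k$ be admissible functions with $|df_i|_g\le1$. For any $\kappa>0$ and $\varepsilon>0$, there exist an admissible metric $g'\ge g$ and admissible functions $u_1,\dots,u_k$ such that
\[
|du_i|_{g'}\le\varepsilon, \qquad
|u_i-f_i|\le 10\sqrt{\frac{\log(4k)}{\kappa}}, \qquad
\Sc(g')\ge\Sc(g)-(4d+4)\kappa .
\]
\end{thm}

It is important that the bound on $|u_i-f_i|$ does not depend on $\varepsilon$.

\subsection{Stretching along one function}

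Fix $\eta\in(0,\frac14]$ and a smooth function $\Theta\colon[0,\infty)\to[0,\infty)$ with
\[
\Theta=0\ \text{ on }[0,\tfrac12], \qquad 0\le\Theta'\le1, \qquad \Theta(s)\ge s-1 .
\]
Put $\alpha(s):=\eta^2s+\Theta(s)$. Then $\alpha(s)/s$ is smooth and positive, and
\begin{equation}\label{eq:alpha}
0<\alpha'(s), \qquad s\alpha'(s)\le1+\alpha(s), \qquad s\le1+\alpha(s).
\end{equation}
For a metric $g$ and a function $u$, we write $p:=|du|_g$, evaluate $\alpha$ at $s=4p^2$, and define
\[
t:=\sqrt{\frac{\alpha}{1+\alpha}}, \qquad
\xi:=t\,\frac{\nabla u}{p}, \qquad
g_u:=g+\alpha\,\frac{du\otimes du}{p^2}.
\]
The vector field $\xi$, the function $t^2$ and the metric $g_u$ are smooth functions of $du$, also where $du=0$. We note that $0\le t<1$, and that $t\le\eta$ whenever $4p^2\le\frac12$.

\begin{lem}\label{lem:identity}
We have $g_u\ge g$, $\ g_u^{-1}=g^{-1}-\xi\otimes\xi$, and $|du|_{g_u}\le\frac12$. On the set $\{p>0\}$, with $e:=\nabla u/p$, we have
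\[
\Sc(g_u)\ge\Sc(g)+(\dv_\mu\xi)^2+2\,\xi(\dv_\mu\xi)+e(t)^2 .
\]
\end{lem}
\begin{proof}
We may work on $\{p>0\}$. Put $m:=(1+\alpha)^{-1/2}$, so that $m^2+t^2=1$. Complete $E_0:=e$ to a local $g$-orthonormal frame by vector fields $E_a$ tangent to the level sets of $u$. Then $mE_0$ and the $E_a$ form a $g_u$-orthonormal frame. This gives the first two claims, and $|du|_{g_u}=mp\le\frac12$ by \eqref{eq:alpha}.

We compare the two frames in the formula of Lemma~\ref{lem:frame}. Write $q(\zeta):=2\zeta(\dv_\mu\zeta)+(\dv_\mu\zeta)^2$. The terms $q(E_a)$ and the structure functions $c_{abc}$ are the same for both frames, and $c_{ab0}=0$ for both. The functions $c_{0ab}$ are multiplied by $m$. Applying $du$ to $[E_0,E_a]$ shows that $c_{0a0}=-E_a\log p$, and for the new frame this becomes $-E_a\log(mp)$.

The quadratic terms of Lemma~\ref{lem:frame} which involve the index $0$ add up to $-|B|^2-\sum_ac_{0a0}^2$, where $B_{ab}:=\frac12(c_{0ab}+c_{0ba})$. Hence
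\begin{equation}\label{eq:diff}
\Sc(g_u)-\Sc(g)=q(e)-q(me)+t^2|B|^2+\sum_a\Big((E_a\log p)^2-(E_a\log(mp))^2\Big).
\end{equation}
The last sum is non-negative, since by \eqref{eq:alpha}
\[
\frac{d\log(mp)}{d\log p}=1-\frac{s\alpha'(s)}{1+\alpha(s)}\in[0,1].
\]
For any function $v$, expanding $\dv_\mu(ve)=e(v)+v\dv_\mu e$ gives
\[
q(ve)=e(e(v^2))-e(v)^2+2e(v^2)\dv_\mu e+v^2q(e).
\]
Adding this identity for $v=m$ and $v=t$ yields $q(e)-q(me)=q(\xi)+e(m)^2+e(t)^2$. The claim now follows from \eqref{eq:diff}.
\end{proof}

\subsection{The choice of the function}

We next prescribe $\dv_\mu\xi$ so that $u$ stays close to a given function $f$. Fix $\kappa>0$ and put
\[
r:=\sqrt{\frac{8\log(1/\eta)}{\kappa}}, \qquad
\beta(y):=\frac{1}{\eta^{-1}e^{-\kappa y^2/8}-1}\quad(|y|<r).
\]
The function $\beta$ is positive and even, and it tends to infinity as $|y|\to r$. Furthermore,
\begin{equation}\label{eq:beta}
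\beta'=\tfrac14\kappa y\,\beta(1+\beta), \qquad\text{and}\qquad \beta(y)\le2\eta\ \text{ if }\ \kappa y^2\le2 .
\end{equation}
With $\tau:=\sqrt{t^2+\eta^2}$, we define $h(y,t):=\kappa y\,(\tau+\beta(y))$ and consider the equation
\begin{equation}\label{eq:PDE}
\dv_\mu\xi=h(u-f,t).
\end{equation}
By Proposition~\ref{prop:PDE}, if $g$ and $f$ are admissible and $|df|_g\le1$, then \eqref{eq:PDE} has an admissible solution with $|u-f|<r$.

\begin{lem}\label{lem:step}
Let $g\ge g_0$ be admissible metrics, let $|df|_{g_0}\le1$, and let $u$ be this solution. Then
\[
\Sc(g_u)\ge\Sc(g)-2\kappa|\xi|_{g_0}^2-6\kappa\eta .
\]
\end{lem}
\begin{proof}
On the interior of $\{p=0\}$ we have $g_u=g$. By continuity, it therefore suffices to work on $\{p>0\}$. Put $y:=u-f$ and $b:=|e|_{g_0}\le1$. Then $e(y)\ge p-b$ and $|\xi|_{g_0}=tb$. Moreover, by \eqref{eq:beta},
\[
h_y=\kappa\tau+\kappa\beta+\tfrac14\kappa^2y^2\beta(1+\beta)>0, \qquad |t\,h_t|\le\kappa|y|\tau .
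\]
Lemma~\ref{lem:identity} and completing the square in $e(t)$ give
\begin{align*}
\Sc(g_u)-\Sc(g)
&\ge h^2+2t\,h_t\,e(t)+e(t)^2+2t\,h_y\,(p-b)\\
&\ge h^2-t^2h_t^2+2t\,h_y\,(p-b)\\
&\ge \kappa^2y^2(2\tau\beta+\beta^2)+2t\,h_y\,(p-b).
\end{align*}
We estimate the contributions of the three summands of $h_y$, using $p-b\ge-1$ and $t\le\min\{\tau,1\}$.

The third summand contributes at least $-\frac12\kappa^2y^2(\tau\beta+\beta^2)$.

The second summand contributes at least $-2\kappa t\beta$. This is at least $-\kappa^2y^2\tau\beta$ if $\kappa y^2\ge2$, and at least $-4\kappa\eta$ otherwise. Thus the second and third contributions are absorbed by $\kappa^2y^2(2\tau\beta+\beta^2)$, up to an error of $4\kappa\eta$.

The first summand contributes $2\kappa t\tau(p-b)$. If $4p^2\le\frac12$, then $t\le\eta$ and $\tau\le1$, so this is at least $-2\kappa\eta$. Otherwise $p>\frac14$, and hence $b-p\le b^2/(4p)\le b^2$. Since $t\tau\le t^2+\eta$, the contribution is then at least $-2\kappa t^2b^2-2\kappa\eta$.

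Adding these estimates proves the lemma.
\end{proof}

\subsection{Stretching along many functions}

\begin{proof}[Proof of Theorem~\ref{thm:stretch}]
We first halve the gradients. Put $\eta:=1/(4k)$ and $g_0:=g$. For $i=1,\dots,k$ in turn, let $u_i$ solve \eqref{eq:PDE} for the metric $g_{i-1}$ and the function $f_i$. Let $\xi_i$ be the associated vector field, and put $g_i:=(g_{i-1})_{u_i}$. Since the metrics increase, we have
\[
|du_i|_{g_k}\le\tfrac12, \qquad |u_i-f_i|<\sqrt{8\log(4k)/\kappa}.
\]
From $g_i^{-1}=g_{i-1}^{-1}-\xi_i\otimes\xi_i$ we obtain
\[
\sum_{i=1}^k|\xi_i|_{g_0}^2=\tr_{g_0}g_0-\tr_{g_k}g_0\le d .
\]
Lemma~\ref{lem:step} therefore gives
\[
\Sc(g_k)\ge\Sc(g)-2\kappa d-6\kappa k\eta\ge\Sc(g)-(2d+2)\kappa .
\]

We now iterate. At stage $j=0,1,\dots$, the current functions have gradient at most $2^{-j}$ in the current metric. We multiply them by $2^j$, apply the above construction with $2^{-j}\kappa$ in place of $\kappa$, and divide by $2^j$. This stage moves each function by at most $2^{-j/2}\sqrt{8\log(4k)/\kappa}$, and it lowers $\Sc$ by at most $2^{-j}(2d+2)\kappa$. After finitely many stages the gradients are at most $\varepsilon$. The stated bounds follow by summing the geometric series, since $\sqrt8/(1-2^{-1/2})<10$.
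\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Closed manifolds}

\begin{prop}\label{prop:closed}
Let $(Y,g)$ be a closed connected oriented Riemannian manifold of even dimension $d$, with a twisting datum $(U,\E,\pS)$. Suppose that, for some $\delta>0$,
\begin{equation}\label{eq:margin}
\tfrac14\scal_g+\pS^2-d^2|R^{\mathrm{tw}}|-d|\nabla\pS|\ge\delta .
\end{equation}
Then $\la\Ah(Y)\ch\Sigma(U)\ch\E\;x,[Y]\ra=0$ for every $x\in H^*(B\pi_1(Y);\Q)$.
\end{prop}
\begin{proof}
We may assume that $x$ has even degree. Let $\Gamma$, $\Omega$ and $Z$ be as in \S\ref{subsec:measured}. We pull $g$ back to $Z$, and we put $\mu:=\dvol_g$ and $\kappa:=\delta/(2d+2)$.

\smallskip\noindent\emph{Step 1: colouring.}
Fix $y_0\in\til Y$. For large $\ell$, choose a smooth function $f\ge0$ on $\til Y$ with $|df|\le1$, which is supported in the open ball of radius $\ell$ about $y_0$ and satisfies $f\ge\ell/4$ on the closed ball of radius $\diam Y$. Let
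\[
S:=\{\gamma\in\Gamma: \operatorname{dist}(y_0,\gamma y_0)\le2\ell\}, \qquad k:=|S| .
\]
Since $\log k=O(\ell)$, we can fix $\ell$ so large that
\begin{equation}\label{eq:ell}
10\sqrt{\log(4k)/\kappa}\le\ell/20 .
\end{equation}

There is a locally constant map $c\colon\Omega\to\{1,\dots,k\}$ with $c(\gamma\omega)\ne c(\omega)$ for all $\gamma\in S\setminus\{1\}$. Indeed, by freeness we can partition $\Omega$ into finitely many clopen sets, each disjoint from its translates by $S\setminus\{1\}$. We colour these sets in turn, giving each $\omega$ the least colour not yet used on $S\omega$. Now define
\[
f_i(\omega,y):=\sum_{\gamma\,:\,c(\gamma^{-1}\omega)=i}f(\gamma^{-1}y), \qquad i=1,\dots,k .
\]
These functions are $\Gamma$-invariant, and hence admissible on $Z$. For fixed $i$ and $\omega$ the summands have disjoint supports, so $|df_i|_g\le1$. Where $f_i>0$, let $\gamma_i(\omega,y)\in\Gamma$ index the non-zero summand. The maps $\gamma_i$ are locally constant and equivariant. At every point, some $f_i$ is at least $\ell/4$.

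\smallskip\noindent\emph{Step 2: a finite complex.}
In the $k$-fold join $\Gamma*\dots*\Gamma$, let $\til\Pi$ be the subcomplex of simplices whose vertices $\gamma,\gamma'$ satisfy $\gamma^{-1}\gamma'\in S$. The group $\Gamma$ acts freely on $\til\Pi$, and the quotient $\Pi$ is a finite complex. We give it the piecewise Euclidean metric, and we pull $x$ back along the map $\Pi\to B\Gamma$ classifying $\til\Pi\to\Pi$. Then
\[
x|_\Pi=\sum_ja_j\ch W_j
\]
for finitely many $a_j\in\Q$ and bundles $W_j\to\Pi$. We realise each $W_j$ as the range of a Lipschitz projection-valued matrix function $\mathsf p_j$ on $\Pi$. All choices so far are independent of the number $\varepsilon>0$ used next.

\smallskip\noindent\emph{Step 3: a slowly varying classifying map.}
Let $g'$ and $u_i$ be given by Theorem~\ref{thm:stretch}. By \eqref{eq:ell} and the choice of $\kappa$, we have
\[
|u_i-f_i|\le\ell/20, \qquad \Sc(g',\mu)\ge\scal_g-2\delta .
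\]
Choose a smooth function $\chi\colon\R\to[0,1]$ which vanishes on $(-\infty,\ell/10]$ and equals $1$ on $[\ell/5,\infty)$. Then $\sum_i\chi(u_i)\ge1$, and $f_i\ge\ell/20$ on the support of $\chi(u_i)$. Hence
\[
\til\lambda:=\sum_{i=1}^k\frac{\chi(u_i)}{\sum_{i'}\chi(u_{i'})}\,[\gamma_i]_i
\]
is a continuous equivariant map $\Omega\times\til Y\to\til\Pi$. Here $[\gamma]_i$ denotes the vertex $\gamma$ of the $i$th factor of the join. The induced map $\lambda\colon Z\to\Pi$ is $C\varepsilon$-Lipschitz along the leaves with respect to $g'$. Here and below, $C$ denotes constants independent of $\varepsilon$.

We mollify $\mathsf p_j\circ\lambda$ along the leaves and take the nearby spectral projection. This gives an admissible projection $\mathsf p_j'$ with $|d\mathsf p_j'|_{g'}\le C\varepsilon$, whose range $W_j'$ is isomorphic to $\lambda^*W_j$. The connection $\mathsf p_j'\circ d$ on $W'_j$ satisfies $|R^{W_j'}|_{g'}\le C\varepsilon^2$. We choose $\varepsilon$ so small that $d^2C\varepsilon^2\le\delta/4$.

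\smallskip\noindent\emph{Step 4: the index.}
Since $g'\ge g$, the functions $|R^{\mathrm{tw}}|$ and $|\nabla\pS|$ have not increased. Lemma~\ref{lem:Lich} and \eqref{eq:margin} therefore show that, on every leaf with the metric $g'$,
\[
\big\|\D_\pS^{W_j'}\psi\big\|^2\ge\big(\delta-\tfrac{\delta}{2}-\tfrac{\delta}{4}\big)\|\psi\|^2 .
\]
The leaves are complete, so these operators have no $L^2$-kernel. By Theorem~\ref{thm:measured}, we conclude that $I(\lambda^*W_j)=0$ for all $j$.

Finally, write $x|_Y=\sum_ia'_i\ch T_i$ with $a_i'\in\Q$ and bundles $T_i\to Y$. The maps $Z\to\Pi\to B\Gamma$ and $Z\to Y\to B\Gamma$ both classify the principal bundle $\Omega\times\til Y\to Z$, so they are homotopic. The Chern character is rationally injective on compact spaces. Hence $\sum_ja_j[\lambda^*W_j]$ equals the pullback of $\sum_ia_i'[T_i]$ in $K^0(Z)\otimes\Q$. Applying $I$ and using \eqref{eq:pullback} completes the proof.
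\end{proof}

\subsection{Reduction to a closed manifold}

We reduce Theorem~\ref{thm:Callias} to Proposition~\ref{prop:closed} by doubling. The use of a potential with a tangent profile follows \cite{CZ24}.

\begin{proof}[Proof of Theorem~\ref{thm:Callias}]
If $d$ is odd, we replace $X$ by $X\times S^1$, and $x$ by its product with the generator of $H^1(S^1;\Q)$. We may thus assume that $d$ is even and that (B2) holds with $d^2$ in place of $(d+1)^2$.

Choose a compact domain $K'$ with smooth boundary which contains $K$ in its interior, and let $Y$ be the double of $K'$. We regard $K'$ as the first half of $Y$, and we pull $U$ and $x$ back along the folding map $Y\to K'\subset X$. The bundle $TY$ is stably isomorphic to the pullback of $TX$. Therefore $TY\oplus U$ becomes spin on the universal cover of each component of $Y$.

Let $\hat c(v)$ denote self-adjoint Clifford multiplication on $\Sigma(V)=\Sigma^+(V)\oplus\Sigma^-(V)$, so that $\hat c(v)^2=|v|^2$. On the first half of $Y$ we put $\E:=\Sigma(V)\otimes T$, and on the second half we put $\E^+=\E^-:=\Sigma^+(V)\otimes T$. We glue along $\partial K'$ by the identity on $\E^+$ and by $\hat c(w/|w|)$ on $\E^-$. Then $\hat c(w/|w|)$ extends to an odd self-adjoint unitary $\pS_0$ on $Y\setminus N$.

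Thus $[\E^+]-[\E^-]$ is the direct image of $[T|_N]$ under the $K$-theoretic Thom isomorphism for the normal bundle $V|_N$. The Riemann--Roch formula for embeddings gives
\begin{equation}\label{eq:Thom}
\big\la\Ah(Y)\ch\Sigma(U)\ch\E\;x,[Y]\big\ra=\pm\big\la\Ah(N)\ch\Sigma(U)\ch T\;x,[N]\big\ra .
\end{equation}
We fix a metric on $Y$ and connections on $U$ and $\E$ which agree with the given ones near $K$. It remains to find a potential satisfying \eqref{eq:margin}.

Put $a:=\pi d/(2\rho)$. For $\rho_1\in(\rho/2,\rho)$, choose a smooth function $\theta$ on $[0,\infty)$ with $0\le\theta'\le1$, such that $\theta(z)=z$ for $z\le\rho/2$ and $\theta=\rho_1$ on a neighbourhood of $[\rho,\infty)$. Define
\[
\phi(z):=a\tan\frac{\pi\theta(z)}{2\rho}, \qquad H:=a\tan\frac{\pi\rho_1}{2\rho}.
\]
We let $\pS:=\phi(|w|)\,\hat c(w)/|w|$ on $K$, and $\pS:=H\pS_0$ on $Y\setminus K$. This endomorphism is smooth, also along $N$. We have
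\[
\max\Big\{\phi'(z),\frac{\phi(z)}{z}\Big\}\le\frac{\pi}{2\rho}\Big(a+\frac{\phi(z)^2}{a}\Big).
\]
For the second entry, this follows from convexity when $z\le\rho/2$, and from $2\phi\le a+\phi^2/a$ when $z\ge\rho/2$.

Since $|\nabla w|\le1$, it follows that $d|\nabla\pS|\le a^2+\pS^2$ on $K$. The left-hand side of \eqref{eq:margin} is therefore at least $\frac14\scal-a^2-d^2|R^{\mathrm{tw}}|$ on $K$, which is positive by (B2). On $Y\setminus K$ it is at least $H^2-CH-C$, with $C$ independent of $\rho_1$, and this is positive when $\rho_1$ is close to $\rho$. We can now apply Proposition~\ref{prop:closed} to each component of $Y$ and use \eqref{eq:Thom}.
\end{proof}

\subsection{The Connes fibration}

The following construction is due to Connes \cite{Con86}, and the estimates are of the kind used in \cite{Zha17,Gro23}. We take two copies of Connes' fibre so that the vertical bundle is spin and of even rank.

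\begin{proof}[Proof of Theorem~\ref{thm:fol}]
Passing to a double cover if necessary, we may assume that $Q$ is oriented. If $l$ is odd, we replace $M$ by $M\times\R$ and $f$ by $f\times\mathrm{id}$, keeping the same leaves. So we may also assume that $l$ is even.

\smallskip\noindent\emph{Step 1: the fibration.}
The inner products on a real vector space form a complete simply connected manifold of non-positive curvature, on which the general linear group acts by isometries. Let $\varpi\colon X\to M$ be the bundle of \emph{pairs} of inner products on $Q$. Then $\pi_1(X)=\pi_1(M)$. The vertical tangent bundle $V_0$ is the sum of two isomorphic oriented bundles, so it is spin and of even rank. The first inner product of each pair defines a tautological metric on $\varpi^*Q$.

Consider a foliation chart with leaf coordinates $y$ and transverse coordinates $z$. The basis $\partial/\partial z_j$ of $Q$ trivialises $X$, giving coordinates $(y,z,\zeta)$ with $\zeta$ in the fibre. The transition maps act on the fibre by isometries which do not depend on $y$. Hence the directions $\partial/\partial y$ define an integrable subbundle $\F\subset TX$ lifting $F$.

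In each chart, $V_0$ and $\varpi^*Q$ have orthonormal frames depending only on $\zeta$. We declare these frames to be parallel, and we patch the resulting connections with a partition of unity. The local connections agree along $\F$. We therefore obtain connections on $V_0$ and $\varpi^*Q$ whose curvatures vanish on $\F\times\F$.

\smallskip\noindent\emph{Step 2: the metric.}
Choose a complement $\mathcal N\cong\varpi^*Q$ of $\F\oplus V_0$ in $TX$. For $L\ge1$, consider the orthogonal sum
\[
g_L:=g_F\oplus L^4g_{\mathcal N}\oplus L^2g_{V_0}.
\]
We claim that, uniformly on compact subsets of $X$,
\begin{equation}\label{eq:adiabatic}
\scal_{g_L}=\scal_F\circ\varpi+O(L^{-1}), \qquad |R^{V_0}|_{g_L}+|R^{\varpi^*Q}|_{g_L}=O(L^{-1}).
\end{equation}
The second estimate holds because the curvatures vanish on $\F\times\F$.

For the first estimate, we choose local $g_1$-orthonormal frames as follows:
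\begin{itemize}
\item a frame $A_a$ of $\F$ lifted from $M$;
\item a frame $C_b$ of $V_0$ depending only on $\zeta$;
\item a frame $B_i$ of $\mathcal N$ whose $\partial/\partial z$-components depend only on $\zeta$.
\end{itemize}
Then
\[
[A_a,A_{a'}]\in\F, \qquad [A_a,C_b]=0, \qquad [A_a,B_i]\in\F\oplus V_0, \qquad [C_b,C_{b'}]\in V_0 .
\]
Now consider the $g_L$-orthonormal frame $(A_a,\,L^{-2}B_i,\,L^{-1}C_b)$. Its structure functions with three indices in $\F$ are those of the leaves of $F$. By the relations above, every other structure function is a negative power of $L$ times a function independent of $L$. The first estimate in \eqref{eq:adiabatic} now follows from Lemma~\ref{lem:frame}.

\smallskip\noindent\emph{Step 3: the section.}
Let $d:=\dim X$, and fix $\rho$ with $(d+1)^2\pi^2/\rho^2<\sigma/2$. Choose a smooth section $o\colon M\to X$. Using the exponential map of the fibres, define a section $w_0$ of $V_0$ by
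\[
w_0(y,z,\zeta):=-\exp_\zeta^{-1}\big(o(y,z)\big).
\]
It vanishes transversally, exactly on $o(M)$, and $|w_0|$ is the fibrewise distance to $o$.

The norm of the derivative of $o$ along $F$, taken in the above trivialisations, is independent of the chart. Let $C_0\ge1$ bound it on the compact set $\{|f|\le2\rho\}$. In non-positive curvature the map $\exp_\zeta^{-1}$ is $1$-Lipschitz. Hence $|\nabla_vw_0|\le C_0|v|$ for all $v\in\F$ lying over this compact set, \emph{uniformly in the fibre variable}. We put
\[
V:=V_0\oplus\R^l, \qquad w:=\tfrac12\big(w_0/C_0,\ f\circ\varpi\big).
\]
Then $K=\{|w|\le\rho\}$ is compact, and $w$ vanishes transversally, exactly on $o(N)$. On $K$ we have
\[
|\nabla w|_{g_L}\le 2^{-1/2}+O(L^{-1}).
\]

\smallskip\noindent\emph{Step 4: conclusion.}
If $TM$ becomes spin on $\til M$, put $U:=0$. Otherwise $F$ does, and we let $U$ be $\varpi^*Q$ or $\varpi^*Q\oplus\R$, whichever has even rank. Since $TX\cong\varpi^*(F\oplus Q)\oplus V_0$, assumption (A) holds in either case.

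Let $T$ be any tensor product of exterior powers of $\varpi^*Q\otimes\C$. By \eqref{eq:adiabatic} and Step~3, assumption (B) holds for the metric $g_L$ when $L$ is large. Since $\Ah(N)=\Ah(F)\Ah(Q)|_N$, Theorem~\ref{thm:Callias} gives
\[
\big\la\Ah(F)\,\Ah(Q)\ch\Sigma(U)\,\ch T\;x,[N]\big\ra=0 .
\]
The Adams operations are polynomials in the exterior powers. Hence the classes $\ch T$ span, over $\Q$, all polynomials in the Pontryagin classes of $Q$ on $N$. The factor $\Ah(Q)\ch\Sigma(U)$ is invertible in this ring, and the theorem follows.
\end{proof}

\appendix
\section{Appendix}

\subsection{Scalar curvature in a moving frame}

\begin{lem}\label{lem:frame}
Let $E_i$ be a local $g$-orthonormal frame, with structure functions $c_{ijk}:=g([E_i,E_j],E_k)$. Then
\[
\Sc(g,\mu)=-\sum_i\Big(2E_i(\dv_\mu E_i)+(\dv_\mu E_i)^2\Big)-\frac14\sum_{i,j,k}c_{ijk}^2-\frac12\sum_{i,j,k}c_{ijk}c_{ikj}.
\]
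For $\mu=\dvol_g$, we have $\dv_\mu E_i=-\sum_jc_{ijj}$.
\end{lem}
\begin{proof}
For vector fields $\xi$ and $\zeta$, and $\mu=e^{-\varphi}\dvol_g$, the Ricci identity gives
\begin{equation}\label{eq:Bochner}
\dv_\mu(\nabla_\zeta\xi)=\zeta(\dv_\mu\xi)+\tr(\nabla\xi\circ\nabla\zeta)+(\Ric+\Hess\varphi)(\xi,\zeta).
\end{equation}
Take $\varphi=0$ and $\xi=\zeta=E_i$, sum over $i$, and use $\sum_i\nabla_{E_i}E_i=-\sum_j(\dv E_j)E_j$. By Koszul's formula,
\[
\sum_i\tr(\nabla E_i\circ\nabla E_i)=\frac14\sum c_{ijk}^2+\frac12\sum c_{ijk}c_{ikj}.
\]
This proves the claim for $\mu=\dvol_g$. Replacing $\dv E_i$ by $\dv E_i-E_i\varphi$ adds $2\Delta\varphi-|\nabla\varphi|^2$ to the right-hand side, as required.
\end{proof}

\subsection{Solving the quasilinear equation}

We use the notation of Section~\ref{sec:stretch}.

\begin{prop}\label{prop:PDE}
Let $g$, $\mu$ and $f$ be admissible, with $|df|_g\le1$. Then \eqref{eq:PDE} has an admissible solution $u$ with $\sup|u-f|<r$.
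\end{prop}
\begin{proof}
The derivative $\mathsf A$ of $\xi$ with respect to $\nabla u$ is symmetric, with eigenvalues $t/p$ and $dt/dp$. By \eqref{eq:alpha}, these are bounded above and below by positive constants when $p$ is bounded. The right-hand side of \eqref{eq:PDE} is a smooth function of $y=u-f$ and $\nabla u$, and $h_y\ge\kappa\eta$.

We first fix $\omega\in\Omega$ and work on the leaf $\{\omega\}\times\til Y$. For $\vartheta\in[0,1]$, we consider \eqref{eq:PDE} with $\vartheta f$ in place of $f$. By a solution we mean one with bounded $C^{2,1/2}$-norm and with $\sup|u-\vartheta f|<r$. By the Schauder estimates, all derivatives of a solution are bounded.

We use Omori's maximum principle \cite{Omo67}. On a complete manifold of bounded curvature, a bounded $C^2$-function $v$ has a sequence of points along which $v\to\sup v$, $\nabla v\to0$ and $\Hess v\le o(1)$. Below, $C$ denotes constants independent of $\vartheta$ and $\omega$.

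\smallskip\noindent\emph{Uniqueness.}
Let $u$ and $u'$ be solutions, and apply the maximum principle to $u-u'$. Along the resulting sequence, the gradients agree in the limit, and $\dv_\mu\xi\le\dv_\mu\xi'+o(1)$. Since $h_y\ge\kappa\eta$, we obtain $\sup(u-u')\le0$. By symmetry, $u=u'$.

\smallskip\noindent\emph{Bound on $u$.}
Apply the maximum principle to $y=u-\vartheta f$. Along the resulting sequence, $\nabla u-\vartheta\nabla f\to0$ and $\Hess u\le\vartheta\Hess f+o(1)$. Hence $h(y,t)\le C+o(1)$. Now $h(y,t)\ge\kappa y\beta(y)$ for $y\ge0$, and this tends to infinity as $y\to r$. The same argument applies to $-y$. Thus $|y|\le r'$ for some $r'<r$ independent of $\vartheta$ and $\omega$.

\smallskip\noindent\emph{Bound on $\nabla u$.}
We have $\nabla\xi=\mathsf A\Hess u$, and $|\xi|\le1$. Taking $\zeta=\nabla u$ in \eqref{eq:Bochner} gives
\begin{align*}
\big\la\nabla u,\nabla(\dv_\mu\xi)\big\ra
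&=\tfrac12\dv_\mu\big(\mathsf A\nabla p^2\big)-\tr\big(\mathsf A(\Hess u)^2\big)-(\Ric+\Hess\varphi)(\xi,\nabla u)\\
&\le\tfrac12\dv_\mu\big(\mathsf A\nabla p^2\big)+Cp .
\end{align*}
Apply the maximum principle to $p^2$. Along the resulting sequence, the right-hand side is at most $Cp+o(1)$. By the equation, the left-hand side equals $h_y\,(p^2-\vartheta\la\nabla f,\nabla u\ra)+o(1)$. It follows that $\sup p\le1+C/(\kappa\eta)$.

\smallskip\noindent\emph{Existence.}
With these bounds, the equation is uniformly elliptic. The interior Hölder estimate for the gradient \cite[Theorem 13.1]{GT01} and the Schauder estimates bound all derivatives of $u$, uniformly in $\vartheta$ and $\omega$. By the Arzelà--Ascoli theorem, the set of $\vartheta$ for which a solution exists is closed. It contains $0$, with $u=0$.

This set is also open. The linearised operator is uniformly elliptic, with zeroth-order coefficient $-h_y\le-\kappa\eta$. Such an operator is an isomorphism between the spaces of functions with bounded $C^{2,1/2}$-norm and bounded $C^{0,1/2}$-norm. Indeed, it is injective by the maximum principle. For surjectivity, one solves Dirichlet problems on an exhaustion and passes to the limit using the maximum principle and the interior Schauder estimates. The implicit function theorem therefore applies, and there is a solution $u_\omega$ for $\vartheta=1$.

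\smallskip\noindent\emph{Admissibility.}
By uniqueness, the function $(\omega,y)\mapsto u_\omega(y)$ is $\Gamma$-invariant. If $\omega_j\to\omega$, the uniform bounds show that every subsequence of $u_{\omega_j}$ has a further subsequence converging smoothly on compact sets to a solution for $\omega$. By uniqueness, this limit is $u_\omega$. Hence $u$ is admissible.
\end{proof}

\end{document}
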